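\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\prob}[1]{\textup{\textsc{#1}}\xspace}
\newcommand{\SAT}{\prob{3-SAT}}
\newcommand{\DIM}{\prob{Poset Dimension}}
\newcommand{\DHS}{\prob{Disjoint Hitting Sets}}
\newcommand{\CC}{\prob{Chain Cover}}
\newcommand{\WCC}{\prob{Window Chain Cover}}
\newcommand{\BC}{\prob{Biclique Cover}}
\newcommand{\WBC}{\prob{Window Biclique Cover}}
\newcommand{\ECC}{\prob{Edge Clique Cover}}
\newcommand{\heading}[1]{\medskip\noindent{\bf #1.\ }}
\newcommand{\eps}{\varepsilon}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\bc}{\mathrm{bc}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{On the fine-grained complexity of poset dimension and boxicity}
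\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \DIM we must decide whether a partial order on $n$ elements is the intersection of $d$ linear orders.
The known algorithms take time $2^{O(n^2)}$ or $2^{O(nd\log n)}$, whereas the known reductions leave room for a $2^{O(n)}$-time algorithm.
We close this gap, up to a factor $n^{o(1)}$ in the exponent.
We give a polynomial-time reduction that turns a \SAT formula with $m$ clauses into a poset of height two with only $O(\sqrt m\log m)$ elements.
Hence, under the Satisfiability Hypothesis of Stearns and Hunt, the dimension cannot be computed in time $2^{O(n^{2-\eps})}$ for any $\eps>0$.
More generally, for every $0<\alpha\le 1$, instances with $d\le n^{\alpha}$ cannot be solved in time $2^{O(n^{1+\alpha-\eps})}$, so exhaustive search has the optimal exponent throughout this range.
We obtain the same bounds for boxicity, cubicity, threshold dimension, \BC (Boolean matrix rank) and \ECC.
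\end{abstract}

\section{Introduction}

The \emph{dimension} of a partially ordered set is the least number of linear orders whose intersection is the given order.
In \DIM the input is a poset with $n$ elements and an integer $d$, and the question is whether the dimension is at most $d$.
The notion is due to Dushnik and Miller~\cite{DM41}, and it is the central parameter in the combinatorics of posets (see the monograph of Trotter~\cite{Trotter}).
Its complexity was one of the twelve open problems listed by Garey and Johnson~\cite{GJ}.
Yannakakis~\cite{Yan82} proved NP-completeness for every fixed $d\ge3$.
Felsner, Musta\c{t}\u{a} and Pergel~\cite{FMP17} settled the last open case for posets of height two, and Chalermsook, Laekhanukit and Nanongkai~\cite{CLN13} showed that approximation within $n^{1-\eps}$ is hard.

Dimension is often described as the analogue for posets of the chromatic number.
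Yet the chromatic number can be computed in time $2^nn^{O(1)}$~\cite{BHK09}, and nothing similar is known for dimension.
One can try all $d$-tuples of linear orders in time $2^{O(nd\log n)}$, or run a dynamic program over sets of incomparable pairs in time $2^{O(n^2)}$.
We know of no algorithm with a smaller order of magnitude in the exponent.
The existing hardness proofs do not explain this.
They start from problems solvable in single-exponential time and do not shrink the instance, so they cannot exclude the running time $2^{O(n)}$.
Is the quadratic exponent necessary?

Lower bounds of this strength are known for few natural problems.
Kowalik, Lauri and Soca\l{}a~\cite{KLS} obtained the exponent $n^{3/2}$ for rainbow coloring, by compressing a formula into a graph with far fewer vertices than the formula has variables.
Kowalik and Soca\l{}a~\cite{KS18} then reached the exponent $n^2$ for list edge coloring.
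Both results were stated under the Exponential Time Hypothesis, whose refutation was announced in October 2026 (see~\cite{MIT} for an account).
The announced algorithms for \SAT have exponents of the form $m^{1-o(1)}$, and they are consistent with the following older and weaker assumption.

\begin{conjecture}[Satisfiability Hypothesis, SH~\cite{SH90}]
For every $\eps>0$, no algorithm solves \SAT on formulas with $m$ clauses in time $2^{O(m^{1-\eps})}$.
\end{conjecture}

Stearns and Hunt phrased the hypothesis for general CNF formulas. The form above is equivalent~\cite[Lemma 2.1]{MIT}.
Our reductions are deterministic and run in polynomial time. SH is used only to turn them into lower bounds.

\heading{Main Result}
We show that, under SH, \DIM has no algorithm with running time $2^{O(n^{2-\eps})}$ for any $\eps>0$, even on posets of height two.
In fact we determine the dependence on both parameters.
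For every fixed $0<\alpha\le1$, the instances with $d\le n^{\alpha}$ can be solved in time $2^{O(n^{1+\alpha}\log n)}$, and we exclude the time $2^{O(n^{1+\alpha-\eps})}$ (Theorem~\ref{thm:dim}).
As far as we know, no lower bound with a superlinear exponent was available for this problem under any standard assumption.

\heading{Remaining Lower Bounds}
Several classical graph parameters have the same gap, and we close it for them as well (Theorem~\ref{thm:others}).
The \emph{boxicity} of a graph is the least $d$ for which it is the intersection graph of axis-parallel boxes in $\mathbb{R}^d$, and the \emph{cubicity} is defined in the same way with unit cubes~\cite{Rob69}.
The \emph{threshold dimension} is the least number of threshold subgraphs that cover all edges~\cite{CH77}.
In \ECC the edges are to be covered by $d$ cliques.
In \BC the edges of a bipartite graph are to be covered by $d$ complete bipartite subgraphs, which is the same as testing whether a zero-one matrix has Boolean rank at most $d$.

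For the last two problems, lower bounds doubly exponential in $d$ were proved by Cygan, Pilipczuk and Pilipczuk~\cite{CPP16} and by Chandran, Issac and Karrenbauer~\cite{CIK16}.
Their instances have $d=O(\log n)$, and such instances can be solved in time $2^{O(n\log n)}$.
Our bounds concern the complementary range, in which $d$ is a power of $n$.

\heading{Origin of the Ideas}
The plan of the proof comes from~\cite{KLS}: let many gadgets share each vertex, work with a version of the problem in which only some pairs are requested, and dispose of the other pairs with a small biclique cover.
Representing a variable by two colors that alternate between neighbors is taken from~\cite{KS18}.
To keep the gadgets from interfering we use the permutation network of Bene\v{s} and Waksman~\cite{Ben64,Wak68}. Routing has long been used to give formulas a regular structure, for instance in~\cite{PS94}.
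Reserving members of a cover by private edges goes back to Orlin~\cite{Orl77}.
The connection of chain graphs with dimension, boxicity, cubicity and threshold dimension is due to Yannakakis~\cite{Yan82}.
Our contribution is a compressed form of \SAT that suits covering problems (Lemma~\ref{lem:compress}), and its translation into covers with very few vertices and very few members (Lemmas~\ref{lem:windows} and~\ref{lem:remove}).
We include proofs of the borrowed lemmas.

\subsection{Notation}

We write $[k]=\{1,\dots,k\}$, and logarithms are binary.
Two instances are \emph{equivalent} if they have the same answer.

A bipartite graph is a triple $B=(X,Y,E)$ with $E\subseteq X\times Y$. The vertices in $X$ are \emph{rows} and those in $Y$ are \emph{columns}.
For $F\subseteq X\times Y$ and a row $x$, let $F(x)=\{y:(x,y)\in F\}$.
We call $F$ a \emph{rectangle} if $F=X'\times Y'$ for some, possibly empty, sets $X'$ and $Y'$.
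We call $F$ a \emph{staircase} if the sets $F(x)$ are linearly ordered by inclusion. Equivalently,
\begin{equation}\label{eq:stair}
(x,y),(x',y')\in F\quad\Longrightarrow\quad (x,y')\in F\ \text{ or }\ (x',y)\in F.
\end{equation}
Staircases are the edge sets of chain graphs, and every rectangle is a staircase.
By $\ch(B)$ and $\bc(B)$ we denote the least number of staircases and of rectangles, respectively, whose union is $E$.
The problem \CC asks whether $\ch(B)\le d$, and \BC asks whether $\bc(B)\le d$.

Two edges $(x,y)$ and $(x',y')$ of $B$ \emph{clash} if neither $(x,y')$ nor $(x',y)$ is an edge.
By~\eqref{eq:stair}, no staircase inside $E$ contains two clashing edges.

\subsection{Organization of the paper}

Section~\ref{sec:dim} proves the lower bound for \DIM, and Section~\ref{sec:others} transfers it to the graph parameters.
Section~\ref{sec:alg} records the matching algorithms. Open questions are collected in Section~\ref{sec:further}.

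\section{Hardness of poset dimension}\label{sec:dim}

A family of $d$ linear orders on $n$ elements is described by about $nd$ numbers.
To match exhaustive search, we must therefore store a variable of the formula in nearly every pair consisting of an element and an order.
Each element then takes part in about $d$ gadgets, and each order in about $n$ of them.
The reduction has four steps, shown in Figure~\ref{fig:map}.

\begin{figure}[h]
\[
\begin{array}{ccccc}
\text{\SAT}&\xrightarrow{\text{Lemma~\ref{lem:compress}}}&\text{\DHS}&\xrightarrow{\text{Lemma~\ref{lem:windows}}}&\text{\WCC}\\[6pt]
&&&&\big\downarrow\ {\scriptstyle\text{Lemma~\ref{lem:remove}}}\\[4pt]
&&\text{\DIM}&\xleftarrow{\text{Lemma~\ref{lem:poset}}}&\text{\CC}
\end{array}
\]
\caption{The sequence of reductions.}\label{fig:map}
\end{figure}

The compression happens in the first step (Section~\ref{sec:compress}).
Its target is a problem in which each vertex of a graph chooses a set of colors.
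Vertices will later become elements, colors will become linear orders, and a clause will be a request that some vertex choose a color from some list.
The difficulty is that every distinct list will cost new elements and new orders.
So the $m$ clauses must share not only few vertices and few colors, but also few lists.
We achieve this by routing the formula through a network in which every step changes a single bit of an address.

In the second step (Section~\ref{sec:windows}) the requests become edges of a bipartite graph, to be covered by staircases that lie in prescribed windows.
The graph also has many edges that carry no request, and a small number of further windows takes care of them.
The third step (Section~\ref{sec:remove}) enforces each window with four new vertices.
The fourth (Section~\ref{sec:poset}) passes from staircases to linear orders.

\subsection{From \SAT to \DHS}\label{sec:compress}

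An instance of \DHS consists of a bipartite graph $Z=(P,Q,E_Z)$, a set $\Gamma$ of \emph{colors}, a family $\T$ of subsets of $\Gamma$ called \emph{lists}, and a set $S\subseteq(P\cup Q)\times\T$ of \emph{requests}.
A \emph{solution} assigns a set $A_v\subseteq\Gamma$ to every $v\in P\cup Q$ so that
\begin{itemize}
\item $A_u\cap A_v=\emptyset$ for every edge $(u,v)\in E_Z$, and
\item $A_v\cap T\ne\emptyset$ for every request $(v,T)\in S$.
\end{itemize}
The question is whether a solution exists.

\begin{lemma}[\cite{Ben64,Wak68}]\label{lem:benes}
Every permutation $\pi$ of $\{0,1\}^b$, where $b\ge1$, can be written as $\pi_{2b-1}\circ\dots\circ\pi_1$, where each $\pi_\ell$ is a permutation that changes no bit other than bit number $|b-\ell|+1$.
The factors can be found in time polynomial in $2^b$.
\end{lemma}

\begin{proof}
We use induction on $b$. The case $b=1$ is trivial.
For $b>1$, define a conflict graph on $\{0,1\}^b$ in which $w$ and $w'$ are adjacent if they differ only in bit $b$, or if $\pi(w)$ and $\pi(w')$ differ only in bit $b$.
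This graph is a union of two perfect matchings, so it has a proper coloring $c$ with colors $0$ and $1$.

Let $\sigma(w)$ be $w$ with bit $b$ replaced by $c(w)$, and let $\sigma'(\pi(w))$ be $\pi(w)$ with bit $b$ replaced by $c(w)$.
Since $c$ is proper, $\sigma$ and $\sigma'$ are permutations.
The permutation $\sigma'\circ\pi\circ\sigma^{-1}$ preserves bit $b$, so it consists of two permutations of $\{0,1\}^{b-1}$.
Decompose both by induction and combine their corresponding factors into $\pi_2,\dots,\pi_{2b-2}$.
Finally, put $\pi_1=\sigma$ and $\pi_{2b-1}=(\sigma')^{-1}$.
\end{proof}

In the next lemma, the parameter $t$ controls the trade-off between vertices and colors.

\begin{lemma}\label{lem:compress}
Given a \SAT formula $\varphi$ with $m\ge2$ clauses and an integer $1\le t\le\sqrt m$, one can construct in polynomial time an equivalent instance of \DHS with
\[
|P|+|Q|=O\Big(\frac mt\log m\Big)\qquad\text{and}\qquad|\Gamma|+|\T|=O(t\log m),
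\]
in which $|P|\ge2$ and every vertex of $Q$ has degree at most two.
\end{lemma}

\begin{proof}
By repeating literals, we may assume that each clause has exactly three of them.

\heading{Addresses}
Let $b_1=\lceil\log(m/t)\rceil$, $b_2=\lceil\log t\rceil+2$ and $b=b_1+b_2$. Then $b\ge3$ and $2^{b-2}\ge m$.
An \emph{address} is a string of $b$ bits, written as a pair $(p,y)$ with $p\in\{0,1\}^{b_1}$ and $y\in\{0,1\}^{b_2}$.
Give every clause its own string of $b-2$ bits. Its three literals receive the addresses obtained by appending $00$, $01$ and $10$ to this string.
Since $b_2\ge2$, these three addresses have the same part $p$.

Let $\pi$ be a permutation of the addresses that has one cycle for each variable, running through all its occurrences, and that fixes the unused addresses.
Call a function $f:\{0,1\}^b\to\{0,1\}$ \emph{good} if $f\circ\pi=f$ and all clauses become true when each occurrence of a variable takes the value of $f$ at its address.
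Then $\varphi$ is satisfiable if and only if a good function exists.
Put $L=2b-1$, and write $\pi=\pi_L\circ\dots\circ\pi_1$ as in Lemma~\ref{lem:benes}.

\heading{A formula on a grid}
A \emph{site} is a pair $(\ell,p)\in\mathbb{Z}_L\times\{0,1\}^{b_1}$, and a \emph{track} is a pair $(\ell,y)\in\mathbb{Z}_L\times\{0,1\}^{b_2}$. In both cases $\ell$ is called the \emph{level}.
We define a formula $\psi$ with a Boolean variable $z(s,\tau)$ for every site $s$ and every track $\tau$.
For every $\ell\in[L]$ and every address $(p,y)$, with $(p',y')=\pi_\ell(p,y)$, the formula contains the equations
\begin{align}
z\big((\ell-1,p),(\ell-1,y)\big)&=z\big((\ell,p'),(\ell-1,y)\big),\label{eq:move}\\
z\big((\ell,p'),(\ell-1,y)\big)&=z\big((\ell,p'),(\ell,y')\big).\label{eq:switch}
\end{align}
It also contains every clause of $\varphi$, where the occurrence with address $(p,y)$ is replaced by $z((0,p),(0,y))$ and keeps its sign.

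We claim that $\psi$ is satisfiable if and only if $\varphi$ is.
Given a satisfying assignment of $\psi$, let $f_\ell(p,y)=z((\ell,p),(\ell,y))$.
Equations~\eqref{eq:move} and~\eqref{eq:switch} give $f_{\ell-1}=f_\ell\circ\pi_\ell$.
Levels are taken modulo $L$, so $f_0=f_L\circ\pi=f_0\circ\pi$. Hence $f_0$ is good.

Conversely, let $f$ be good. Put $f_0=f$ and $f_\ell=f_{\ell-1}\circ\pi_\ell^{-1}$ for $\ell\in[L]$.
Then $f_L=f_0$, so we may set $z((\ell,p),(\ell,y))=f_\ell(p,y)$ for all levels $\ell$.
This satisfies the clauses, and it gives equal values to the left side of~\eqref{eq:move} and the right side of~\eqref{eq:switch}.
The variable that these two equations share has a site and a track of different levels, so it has no value yet.
It occurs in no other equation. Indeed, $\pi_\ell$ can change only one bit, which lies either in $p$ or in $y$. So the map $(p,y)\mapsto(p',y)$ is either $\pi_\ell$ or the identity, and in both cases it is injective.
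We can thus give the shared variable the required value. The remaining variables are set arbitrarily, and the claim follows.

Rewrite each equation~\eqref{eq:switch} as two clauses with two literals each.
Now $\psi$ consists of the equations~\eqref{eq:move}, each of which involves a single track, and of clauses, each of which involves a single site.

\heading{Construction}
Let $P$ be the set of sites.
A \emph{link} is a pair of sites that appear together in an equation~\eqref{eq:move}.
The set $Q$ contains every link, which is adjacent to its two sites. It also contains a \emph{guard} $\hat s$ for every site $s$, which is adjacent only to $s$.
The colors are the pairs $(\tau,\beta)$, where $\tau$ is a track and $\beta\in\{0,1\}$.
Let $D_\tau=\{(\tau,0),(\tau,1)\}$. We make the following requests.
\begin{enumerate}
\item[(R1)] For every site $s$ and every track $\tau$, the requests $(s,D_\tau)$ and $(\hat s,D_\tau)$.
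\item[(R2)] For every equation $z(s,\tau)=z(s',\tau)$ of type~\eqref{eq:move}, the request $(\{s,s'\},D_\tau)$.
\item[(R3)] For every clause $\bigvee_i\,[z(s,\tau_i)=\beta_i]$ of $\psi$, the request $(s,T)$, where $T$ consists of the colors $(\tau_i,\beta_i)$.
\end{enumerate}
The family $\T$ consists of the lists that occur in these requests.

\heading{Size}
There are $L2^{b_1}=O((m/t)\log m)$ sites.
In~\eqref{eq:move}, once $\ell$ and $p$ are fixed, there are at most two possibilities for $p'$.
So there are at most $2|P|$ links, and $|Q|\le3|P|$.

There are $2L2^{b_2}$ colors and $L2^{b_2}$ lists $D_\tau$.
A list that comes from~\eqref{eq:switch} is determined by $\ell$, by $y$, by one of at most two possibilities for $y'$, and by one of two sign patterns. This gives at most $4L2^{b_2}$ lists.
A list that comes from a clause of $\varphi$ is determined by the first $b_2-2$ bits of $y$ and by three signs. This gives at most $2\cdot2^{b_2}$ lists.
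Thus $|\Gamma|+|\T|=O(t\log m)$.

\heading{From an assignment to a solution}
Let $z$ satisfy $\psi$.
For a site $s$, let $A_s$ consist of the colors $(\tau,z(s,\tau))$ over all tracks $\tau$.
Give every vertex of $Q$ all the colors that none of its neighbors has.
Adjacent vertices then have disjoint sets, and the requests (R1) and (R3) are met.
In a request (R2), the sets $A_s$ and $A_{s'}$ contain the same color of $D_\tau$, so the link has the other one.

\heading{From a solution to an assignment}
Let $(A_v)$ be a solution.
The sets $A_s$ and $A_{\hat s}$ are disjoint and both meet $D_\tau$. So $A_s$ contains exactly one color $(\tau,\beta)$ of $D_\tau$, and we put $z(s,\tau)=\beta$.
The requests (R3) say that all clauses of $\psi$ are true.
In a request (R2), the link has a color of $D_\tau$ that belongs to neither $A_s$ nor $A_{s'}$. Both sets then contain the other color of $D_\tau$, so the equation holds.
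Hence $z$ satisfies $\psi$.
\end{proof}

\subsection{From \DHS to \WCC}\label{sec:windows}

An instance of \WCC is a bipartite graph $(X,Y,E)$ together with rectangles $W_1,\dots,W_d\subseteq X\times Y$, called \emph{windows}. A window may contain non-edges.
The question is whether there are staircases $F_i\subseteq W_i$ with $F_1\cup\dots\cup F_d=E$.
The problem \WBC is the same, except that each $F_i$ must be a rectangle. It will be needed in Section~\ref{sec:others}.

The complement of a graph of small degree can be covered by few bicliques, as shown by Alon~\cite{Alon86} and Jukna~\cite{Juk09}.
The following explicit version is enough for us.

\begin{lemma}\label{lem:cover}
Let $Z=(P,Q,E_Z)$ be a bipartite graph with $|P|\ge2$ in which every vertex of $Q$ has degree at most two.
Then $(P\times Q)\setminus E_Z$ is a union of at most $4\lceil\log|P|\rceil^2$ rectangles, which can be found in polynomial time.
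\end{lemma}

\begin{proof}
Label the vertices of $P$ with distinct strings of $\lceil\log|P|\rceil$ bits.
For every two positions $i,j$ and every two bits $\beta,\beta'$, take the rectangle $P'\times Q'$ defined as follows. The set $P'$ consists of the vertices whose label has $\beta$ at position $i$ and $\beta'$ at position $j$. The set $Q'$ consists of the vertices of $Q$ with no neighbor in $P'$.
No such rectangle contains an edge.

Let $(u,v)$ be a non-edge. Since $v$ has at most two neighbors, there are positions $i,j$ such that each of these neighbors differs from $u$ at $i$ or at $j$.
The rectangle given by $i$, $j$ and the corresponding bits of $u$ contains $(u,v)$.
\end{proof}

\begin{lemma}\label{lem:windows}
Given an instance of \DHS in which $|P|\ge2$ and every vertex of $Q$ has degree at most two, one can construct in polynomial time an equivalent instance of \WCC and an equivalent instance of \WBC.
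Each has $|P|+|Q|+2|\T|$ vertices and $|\Gamma|+2|\T|+O(\log^2|P|)$ windows.
\end{lemma}

\begin{proof}
We describe the instance of \WCC and indicate the changes for \WBC at the end.

\heading{Construction}
For every list $T\in\T$ create a row $r_T$ and a column $k_T$, and let $R$ and $K$ be the sets of these rows and columns.
Put $X=P\cup R$, $Y=Q\cup K$ and
\[
E=\big((P\times Q)\setminus E_Z\big)\ \cup\ (P\times K)\ \cup\ (R\times Q).
\]
The \emph{request edges} are the edges $(u,k_T)$ with $u\in P$ and $(u,T)\in S$, and the edges $(r_T,v)$ with $v\in Q$ and $(v,T)\in S$.

For every color $g$, let $R_g=\{r_T:g\in T\}$ and $K_g=\{k_T:g\in T\}$, and create the window
\[
W_g=(P\cup R_g)\times(Q\cup K_g).
\]
The other windows are called \emph{fillers}. They are the rectangles of Lemma~\ref{lem:cover} and, for every $T\in\T$, the two rectangles
\[
\{u\in P:(u,T)\notin S\}\times\{k_T\}\qquad\text{and}\qquad\{r_T\}\times\{v\in Q:(v,T)\notin S\}.
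\]
The union of the fillers is exactly the set of edges that are not request edges.

\heading{From a solution to a cover}
Let $(A_v)$ be a solution. In every filler, take the whole window.
For a color $g$, let $P_g=\{u\in P:g\in A_u\}$ and $Q_g=\{v\in Q:g\in A_v\}$, and put
\[
F_g=\big(P_g\times(Q_g\cup K_g)\big)\cup(R_g\times Q_g).
\]
No edge of $Z$ joins $P_g$ to $Q_g$, so $F_g\subseteq E\cap W_g$.
Each set $F_g(x)$ is one of $\emptyset$, $Q_g$ and $Q_g\cup K_g$, so $F_g$ is a staircase.
The request edge of a request $(v,T)$ lies in $F_g$ for any $g\in A_v\cap T$.
Hence all edges are covered.

\heading{From a cover to a solution}
Given a cover, let $F_g$ be its staircase in the window $W_g$.
For $u\in P$, put $g$ into $A_u$ if $F_g$ contains an edge of the form $(u,k_T)$.
For $v\in Q$, put $g$ into $A_v$ if $F_g$ contains an edge of the form $(r_T,v)$.

The request edge of a request $(v,T)$ lies in no filler, so it belongs to some $F_g\subseteq W_g$.
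Then $g\in T$ by the definition of $W_g$, and $g\in A_v$. So all requests are met.

Suppose that $g\in A_u\cap A_v$ for some $u\in P$ and $v\in Q$.
Then $F_g$ contains edges $(u,k_T)$ and $(r_{T'},v)$.
Since $(r_{T'},k_T)\notin E$, property~\eqref{eq:stair} gives $(u,v)\in F_g$. Thus $(u,v)\notin E_Z$, as a solution requires.

\heading{Rectangles}
For \WBC, add $R\times K$ to $E$ and make it one more filler.
In the first direction, use $F_g=(P_g\cup R_g)\times(Q_g\cup K_g)$.
In the second, $(u,v)\in F_g$ follows directly from the fact that $F_g$ is a rectangle.
Nothing else changes.
\end{proof}

\subsection{From \WCC to \CC}\label{sec:remove}

A single private edge is enough to confine a rectangle to a window, but not a staircase, because~\eqref{eq:stair} offers two alternatives.
We use two private edges. One restricts the columns and the other restricts the rows.

\begin{lemma}\label{lem:remove}
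Given an instance of \WCC with $d$ windows, one can construct in polynomial time a bipartite graph $B'$ with $4d$ more vertices such that the instance has answer YES if and only if $\ch(B')\le d$.
\end{lemma}

\begin{proof}
Let the graph be $(X,Y,E)$ and let the windows be $W_i=X_i\times Y_i$.

\heading{Construction}
For each $i\in[d]$ add rows $a_i,a_i'$, columns $b_i,b_i'$ and the edges
\[
N_i=\big(\{a_i\}\times(Y_i\cup\{b_i,b_i'\})\big)\ \cup\ \big((X_i\cup\{a_i'\})\times\{b_i'\}\big).
\]
Let $B'$ be the resulting graph. Note that $b_i$ is adjacent only to $a_i$, that $a_i'$ is adjacent only to $b_i'$, and that new vertices with different indices are not adjacent.

\heading{Equivalence}
Suppose that staircases $F_i\subseteq W_i$ have union $E$.
In $F_i\cup N_i$, the row $a_i'$ has neighborhood $\{b_i'\}$, a row $x\in X_i$ has neighborhood $F_i(x)\cup\{b_i'\}$, and the row $a_i$ has neighborhood $Y_i\cup\{b_i,b_i'\}$. All other rows have no neighbors.
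These sets are nested, so $F_i\cup N_i$ is a staircase. Hence $\ch(B')\le d$.

Conversely, suppose that the edge set of $B'$ is the union of $d$ staircases.
The $d$ edges $(a_i,b_i)$ clash pairwise, so we can name the staircases $F_1',\dots,F_d'$ in such a way that $(a_i,b_i)\in F_i'$.
The edge $(a_i',b_i')$ clashes with $(a_j,b_j)$ for every $j\ne i$, so it also belongs to $F_i'$.

Let $F_i=F_i'\cap(X\times Y)$. These sets are staircases, and their union is $E$.
Take any $(x,y)\in F_i$.
It does not clash with $(a_i,b_i)$, and $(x,b_i)$ is not an edge. So $(a_i,y)$ is an edge, that is, $y\in Y_i$.
It does not clash with $(a_i',b_i')$, and $(a_i',y)$ is not an edge. So $(x,b_i')$ is an edge, that is, $x\in X_i$.
Therefore $F_i\subseteq W_i$.
\end{proof}

\subsection{From \CC to \DIM}\label{sec:poset}

This step is a variant of the correspondence used by Yannakakis~\cite{Yan82}.

\begin{proposition}[Folklore]\label{prop:order}
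For every staircase $F\subseteq X\times Y$ there is a linear order $\prec$ on $X\cup Y$ such that, for $x\in X$ and $y\in Y$, we have $y\prec x$ if and only if $(x,y)\in F$.
\end{proposition}

\begin{proof}
List the rows so that the sets $F(x)$ increase.
Insert each column $y$ before the first row $x$ with $y\in F(x)$ and after all earlier rows. If there is no such row, put $y$ after all rows.
\end{proof}

\begin{lemma}\label{lem:poset}
Given a bipartite graph $B=(X,Y,E)$ with $E\ne\emptyset$, one can construct in polynomial time a poset of height two that has $|X|+|Y|+2$ elements and dimension $\ch(B)+1$.
\end{lemma}

\begin{proof}
Add to $B$ a row $x_0$, a column $y_0$ and the edge $(x_0,y_0)$, and call the result $(X^+,Y^+,E^+)$.
The poset has ground set $X^+\cup Y^+$. Its strict relations are $x<y$ for all $x\in X^+$ and $y\in Y^+$ with $(x,y)\notin E^+$.

\heading{From linear orders to a cover}
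Suppose that the poset is the intersection of $k$ linear orders.
For each of these orders $\prec$, the set $\{(x,y)\in X^+\times Y^+:y\prec x\}$ is a staircase contained in $E^+$.
The ends of every edge are incomparable, so these $k$ staircases cover $E^+$.
One of them contains $(x_0,y_0)$, which clashes with every edge of $E$.
The other $k-1$ therefore cover $E$, and $\ch(B)\le k-1$.

\heading{From a cover to linear orders}
Let $E$ be the union of staircases $F_1,\dots,F_k$, where $k\ge1$.
Let $\prec_i$ be the order that Proposition~\ref{prop:order} gives for $F_i$, with $x_0$ added as the first element and $y_0$ as the last.
Define one more order $\prec_0$. It lists $X$ in the reverse of $\prec_1$, then $y_0$, then $x_0$, and then $Y$ in the reverse of $\prec_1$.
All $k+1$ orders extend the poset.

It remains to check that every incomparable pair appears in both directions.
Two elements of $X^+$, two elements of $Y^+$, and the pair $x_0,y_0$ are ordered oppositely by $\prec_0$ and $\prec_1$.
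Any other incomparable pair is an edge $(x,y)\in F_i$ for some $i$, and then $x\prec_0y$ and $y\prec_ix$.
So the dimension is at most $k+1$.
\end{proof}

\subsection{Putting everything together}

We apply Lemmas~\ref{lem:compress},~\ref{lem:windows} and~\ref{lem:remove} in turn.
As $t\le\sqrt m\le m/t$, the terms $t\log m$ and $\log^2m$ are absorbed in the number of vertices.

\begin{corollary}\label{cor:chain}
Given a \SAT formula with $m\ge2$ clauses and an integer $1\le t\le\sqrt m$, one can construct in polynomial time an equivalent instance $(B,d)$ of \CC in which $B$ has at least one edge and $O((m/t)\log m)$ vertices, and $d=O(t\log m+\log^2m)$.
\end{corollary}

For $t=\lfloor\sqrt m\rfloor$, Lemma~\ref{lem:poset} now gives the poset with $O(\sqrt m\log m)$ elements promised in the abstract.
Other values of $t$ give the full trade-off.

\begin{theorem}\label{thm:dim}
Let $0<\alpha\le1$ and $\eps>0$. Unless SH fails, no algorithm solves \DIM in time $2^{O(n^{1+\alpha-\eps})}$, even on posets of height two with $d\le n^\alpha$.
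In particular, the dimension cannot be computed in time $2^{O(n^{2-\eps})}$.
\end{theorem}

\begin{proof}
We may assume that $\eps<1$. We may also assume that $\alpha$ is rational, by decreasing $\alpha$ and $\eps$ by the same small amount.
Apply Corollary~\ref{cor:chain} with $t=\lfloor m^{\alpha/(1+\alpha)}\rfloor$.
The graph $B$ has $O(m^{1/(1+\alpha)}\log m)$ vertices, and $d=O(m^{\alpha/(1+\alpha)}\log m)$.
Add isolated vertices, if necessary, until $B$ has at least $(d+2)^{1/\alpha}$ vertices. This does not change $\ch(B)$.

Lemma~\ref{lem:poset} yields a poset of height two with
\[
n=O\big(m^{1/(1+\alpha)}\log^{1/\alpha}m\big)
\]
elements. Its dimension is at most $d+1$ if and only if the formula is satisfiable, and $d+1\le n^\alpha$.
Since $\eps/(1+\alpha)\ge\eps/2$, we have $n^{1+\alpha-\eps}=O(m^{1-\eps/3})$.
An algorithm as in the statement would thus solve \SAT in time $2^{O(m^{1-\eps/3})}$, contradicting SH.
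\end{proof}

\section{Hardness of related problems}\label{sec:others}

\subsection{From \CC to boxicity, cubicity and threshold dimension}

Projecting boxes onto the axes shows that the boxicity of $G$ is the least number of interval graphs on $V(G)$ whose intersection is $G$.
The same holds for cubicity and unit interval graphs.
We use two standard facts about threshold graphs~\cite{CH77,MP95}.
First, a threshold graph has no four distinct vertices $a,b,a',b'$ such that $ab$ and $a'b'$ are edges while $ab'$ and $a'b$ are not.
Second, a graph that splits into a clique and an independent set is a threshold graph if the edges between the two parts form a staircase.

\begin{lemma}[\cite{Yan82}]\label{lem:box}
Let $B=(X,Y,E)$ be a bipartite graph with $E\ne\emptyset$.
Let $G_1$ be the complement of $B$ on the vertex set $X\cup Y$, and let $G_2$ be obtained from $B$ by turning $X$ into a clique.
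Then the boxicity of $G_1$, the cubicity of $G_1$ and the threshold dimension of $G_2$ are all equal to $\ch(B)$.
\end{lemma}

\begin{proof}
The non-edges of an interval supergraph $H$ of $G_1$ form a subset of $E$.
If this subset violated~\eqref{eq:stair}, then $x,x',y,y'$ would be an induced $4$-cycle in $H$, which is impossible.
So the boxicity of $G_1$ is at least $\ch(B)$.

Conversely, let $F\subseteq E$ be a staircase.
Choose a map $h:X\cup Y\to(0,1)$ that is strictly increasing in the order of Proposition~\ref{prop:order}.
Give each column $y$ the interval $[h(y),h(y)+1]$, and each row $x$ the interval $[h(x)+1,h(x)+2]$.
Two of these intervals are disjoint exactly when they belong to the ends of an edge of $F$.
So the cubicity of $G_1$ is at most $\ch(B)$, and boxicity never exceeds cubicity.

By the first fact above, the edges of a threshold subgraph of $G_2$ that join $X$ to $Y$ form a staircase.
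By the second, any staircase in $E$, together with the clique on $X$, is a threshold subgraph of $G_2$.
This gives the last equality.
\end{proof}

\subsection{From \WBC to \BC and \ECC}

\begin{lemma}\label{lem:bc}
Given an instance of \WBC with $d$ windows, one can construct in polynomial time a bipartite graph $B'$ with $6d$ more vertices such that the instance has answer YES if and only if $\bc(B')\le3d$.
\end{lemma}

\begin{proof}
Let the graph be $(X,Y,E)$ and let the windows be $W_i=X_i\times Y_i$.

\heading{Construction}
For each $i\in[d]$ add rows $a_i,a_i',a_i''$ and columns $b_i,b_i',b_i''$. Add the edge $(a_i,b_i)$ and all edges of the rectangles
\[
N_i'=\{a_i,a_i'\}\times(Y_i\cup\{b_i'\})\qquad\text{and}\qquad N_i''=(X_i\cup\{a_i''\})\times\{b_i,b_i''\}.
\]

\heading{Equivalence}
Suppose that $E$ is the union of rectangles $X_i'\times Y_i'$ with $X_i'\subseteq X_i$ and $Y_i'\subseteq Y_i$.
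Then the edge set of $B'$ is the union of the $3d$ rectangles $N_i'$, $N_i''$ and $(X_i'\cup\{a_i\})\times(Y_i'\cup\{b_i\})$.

Conversely, suppose that the edge set of $B'$ is the union of $3d$ rectangles.
Consider the $3d$ edges $(a_i,b_i)$, $(a_i',b_i')$ and $(a_i'',b_i'')$.
New vertices with different indices are not adjacent, and the pairs $(a_i',b_i)$, $(a_i,b_i'')$ and $(a_i',b_i'')$ are not edges.
So no rectangle of the cover contains two of these edges, and hence each contains exactly one.

The column $b_i'$ has no neighbor in $X$, and the row $a_i''$ has no neighbor in $Y$.
Thus the rectangles through $(a_i',b_i')$ and $(a_i'',b_i'')$ contain no edge of $E$.
It follows that $E$ is covered by the $d$ rectangles through the edges $(a_i,b_i)$.
The neighbors of $b_i$ in $X$ form $X_i$, and the neighbors of $a_i$ in $Y$ form $Y_i$.
So the $i$-th of these rectangles, restricted to $X\times Y$, lies in $W_i$.
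\end{proof}

The last reduction is standard; compare~\cite{Orl77}.

\begin{lemma}\label{lem:ecc}
Let $B=(X,Y,E)$ be a bipartite graph with $E\ne\emptyset$.
Add two vertices $x_0,y_0$, and turn $X\cup\{x_0\}$ and $Y\cup\{y_0\}$ into cliques.
The least number of cliques that cover the edges of the resulting graph is $\bc(B)+2$.
\end{lemma}

\begin{proof}
A rectangle $X'\times Y'\subseteq E$ gives the clique $X'\cup Y'$, and the two new cliques cover all edges outside $E$.
Conversely, any cover has a clique containing $x_0$ and a different clique containing $y_0$. Neither contains an edge of $E$.
The edges of $E$ inside any other clique form a rectangle.
\end{proof}

\begin{theorem}\label{thm:others}
Let $0<\alpha\le1$ and $\eps>0$. Unless SH fails, none of the following problems can be solved in time $2^{O(n^{1+\alpha-\eps})}$ on graphs with $n$ vertices, even when $d\le n^\alpha$:
\begin{enumerate}
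\item[(i)] deciding whether the boxicity, or the cubicity, of a co-bipartite graph is at most $d$;
\item[(ii)] deciding whether the threshold dimension of a split graph is at most $d$;
\item[(iii)] \CC, \BC and \ECC.
\end{enumerate}
In particular, none of these parameters can be computed in time $2^{O(n^{2-\eps})}$.
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:compress},~\ref{lem:windows} and~\ref{lem:bc} show that Corollary~\ref{cor:chain} also holds with \BC in place of \CC.
For either problem, choose $t$ and add isolated vertices as in the proof of Theorem~\ref{thm:dim}.
Then apply Lemma~\ref{lem:box} or Lemma~\ref{lem:ecc} where needed.
These lemmas increase the number of vertices and the target by at most two, so the calculation in that proof applies unchanged.
\end{proof}

\section{Matching algorithms}\label{sec:alg}

The following simple bounds show that the exponents in Theorems~\ref{thm:dim} and~\ref{thm:others} cannot be increased.

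\begin{proposition}[Folklore]
Each problem in Theorems~\ref{thm:dim} and~\ref{thm:others} can be solved in time $2^{O(n^2)}$, and also in time $2^{O(nd\log n)}$.
\end{proposition}

\begin{proof}
Each problem asks for a cover of at most $n^2$ items by $d$ sets, chosen from a family that can be listed in time $2^{O(n\log n)}$.
For dimension, the items are the ordered incomparable pairs, and the sets correspond to linear extensions.
For boxicity and cubicity, the items are the non-edges. The sets correspond to (unit) interval supergraphs, each of which is determined by the order of $2n$ endpoints.
In the remaining problems the items are the edges, and a threshold graph, staircase, rectangle or clique is determined by an ordering of the vertices and one bit per vertex.
Dynamic programming over subsets of the items gives the first bound. Trying all $d$-tuples of sets gives the second.
\end{proof}

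\section{Further Work}\label{sec:further}

Our bounds are for exact computation.
The greedy algorithm for set cover approximates all the parameters above within a factor $O(\log n)$ in time $2^{O(n\log n)}$.
Our instances say nothing about constant factors, since two unrestricted staircases suffice to cover all request edges.
We expect that this is only a weakness of the construction.

\begin{conjecture}
There is a constant $c>1$ such that, under SH, the dimension of a poset cannot be approximated within the factor $c$ in time $2^{O(n^{2-\eps})}$ for any $\eps>0$.
\end{conjecture}

A lower bound based on SH does not detect logarithmic factors in the exponent, so two finer questions remain.
Can the dimension be computed in time $2^{o(n^2)}$?
Can dimension at most three, or boxicity at most two, be recognized in time $2^{O(n)}$?

Finally, our last steps rely on the fact that a single pair of edges can be forbidden from lying in the same member of a cover.
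This is not available when the edges are to be covered by planar graphs.
It would be interesting to know whether the thickness of a graph also requires time $2^{n^{2-o(1)}}$.

\end{document}
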